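\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}

\title{Families of abelian varieties dominated by curves of small genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every complex abelian variety is a quotient of a Jacobian. We prove that a Hodge generic family of $n$-dimensional quotients of genus $g$ Jacobians has fewer than $2n\log_2(4g)$ moduli. The same bound holds for Hodge generic families with multiplication by a totally real or an imaginary quadratic field. When $g$ is polynomial in $n$, the bound is optimal up to the logarithmic factor.
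\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $A$ be a complex abelian variety of dimension $n$. We say that $A$ is \emph{dominated in genus $g$} if there is a surjective homomorphism $J(C)\to A$, where $C$ is a smooth connected projective curve of genus $g$. If $A$ is simple, this means that such a curve has a nonconstant morphism to $A$. Every abelian variety is dominated in some genus, as one sees by cutting it with hyperplanes, but the genus obtained in this way is at least of the size of $n!$.

It is a classical problem to describe large families of abelian varieties by means of curves of small genus. The moduli space $\calA_n$ of principally polarized abelian varieties has dimension $n(n+1)/2$. Jacobians give $3n-3$ moduli with $g=n$, and they are dense in $\calA_n$ for $n\leq3$. Prym varieties have $g=2n+1$. They are dense for $n\leq5$ and give $3n$ moduli for $n\geq5$. Alexeev, Donagi, Farkas, Izadi, and Ortega \cite{ADFIO} reached the general point of $\calA_6$ with curves of genus $46$.

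This leads to the following question: how many moduli can a family of $n$-dimensional abelian varieties have if its members are dominated in genus $g$? Counting the moduli of the curves gives the upper bound $3g-3$. For the family of all abelian varieties, the best published result is due to Pirola.

\begin{thm}[Pirola: {\cite{Pirola}}]\label{thm:pirola}
A curve on a very general abelian variety of dimension $n\geq4$ has geometric genus greater than $n(n-1)/2$.
\end{thm}

Bardelli and Pirola \cite{BP} determined the curves of genus $n$ on a very general Jacobian, and Marcucci, Naranjo, and Pirola \cite{MNP} extended this to families of Jacobians of small codimension. Tsimerman \cite{Tsimerman} showed that for $n\geq4$ and $g\leq2n-1$ there are abelian varieties over $\Qbar$ which are not dominated in genus $g$. Engel and Schreieder \cite{EngelSchreieder} recently proved an exponential lower bound for the degree of a curve on a very general principally polarized abelian variety. The gap between their bound and Theorem \ref{thm:pirola} is pointed out in \cite[Example 4.7]{Alvarado}.

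These results leave open the possibility that curves of genus polynomial in $n$ account for a positive proportion of the moduli of $\calA_n$. We show that they account for only $O(n\log n)$ of them.

We work in the following setting. Let $F$ be a totally real number field or an imaginary quadratic field. Let $V$ be an $F$-vector space with $\dim_\Q V=2n$, and let $\psi$ be a nondegenerate alternating $\Q$-bilinear form on $V$ such that $\psi(ax,y)=\psi(x,\bar ay)$ for $a\in F$. Denote by $X$ the Hermitian symmetric domain of $F$-linear complex structures on $V_\R$ which are polarized by $\psi$. After choosing a lattice in $V$ and a neat congruence subgroup $\Gamma$ preserving it, we get a Shimura variety
\[S=\Gamma\backslash X\]
carrying a family $(A_z)_{z\in S}$ of abelian varieties of dimension $n$. For $F=\Q$ these are the moduli spaces of polarized abelian varieties with level structure. The other totally real fields give abelian varieties with real multiplication, and the imaginary quadratic fields give, among others, the abelian varieties of Weil type.

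\begin{definition}
An irreducible subvariety of $S$ or of $\calA_n$ is \emph{Hodge generic} if it is not contained in a proper special subvariety.
\end{definition}

For example, a subvariety of $\calA_n$ is Hodge generic if its monodromy group is Zariski dense in $\operatorname{Sp}_{2n}$. We can now state our main result.

\begin{thm}\label{thm:main}
Let $Z\subseteq S$ be a Hodge generic subvariety, and suppose that $A_z$ is dominated in genus $g$ for very general $z\in Z$. Then
\[\dim Z<2n\log_2(4g).\]
Moreover, if $F=\Q$ and $\dim Z\geq mn-\binom m2$ for an integer $1\leq m\leq n$, then
\[2g-1\geq2^{(m-1)/2}.\]
\end{thm}

Thus, for a fixed $c\geq1$, the largest dimension of a Hodge generic subvariety of $\calA_n$ dominated in genus at most $n^c$ lies between $3n-3$ and $2n(c\log_2n+2)$. At the other extreme, a Hodge generic family with at least $\varepsilon n^2$ moduli requires curves of genus exponential in $n$.

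The theorem can also be read as a statement about a single abelian variety.

\begin{cor}\label{cor:single}
Let $A$ be a principally polarized complex abelian variety with Mumford--Tate group $\operatorname{GSp}_{2n}$. If its field of moduli has transcendence degree $D$, then every curve on $A$ has geometric genus greater than $\frac14\cdot2^{D/(2n)}$.
\end{cor}

Another consequence concerns effective multiples of the minimal class. It applies in particular to Prym--Tyurin varieties of exponent $c$.

\begin{cor}\label{cor:prym}
Let $Z\subseteq\calA_n$ be Hodge generic and let $c$ be a positive integer. If $c\,\theta^{n-1}/(n-1)!$ is the class of an effective cycle on the very general member $(A,\theta)$ of $Z$, then $\dim Z<4n\log_2(5cn)$.
\end{cor}

The remaining sections have the following contents.
\begin{itemize}
\item Section \ref{sec:prelim} collects the known results that we use, on degenerating abelian varieties and on functional transcendence.
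\item Section \ref{sec:points} bounds the genus of a curve which passes through several generic points of a generic abelian variety.
\item Section \ref{sec:factor} shows that a Hodge generic family with at least $mn$ moduli has members with any prescribed isogeny factor of dimension $m$.
\item Section \ref{sec:proof} deduces Theorem \ref{thm:main} and the two corollaries.
\end{itemize}

In Section \ref{sec:points} we let the abelian variety degenerate with toric rank $1$. Each marked point of the curve then either accounts for a component of the limit curve which maps nontrivially to the abelian part, or it produces two marked points on such components. The new points are again generic, so the step can be repeated. Degenerations with a generic extension class were used for related problems in \cite{BP,MNP}. The density statement in Section \ref{sec:factor} belongs to a line of work started by Colombo and Pirola \cite{CP}, Izadi \cite{Izadi}, and Chai \cite{Chai}. The idea of proving such statements with the Ax--Schanuel theorem is taken from \cite{EterovicScanlon,KU,GMST}.

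Two questions are not answered by our method. First, we do not know whether the logarithm is needed when $g$ is polynomial in $n$. Second, we cannot treat every family which lies in a proper special subvariety of $\calA_n$. A CM field of degree at least $4$ can give a compact Shimura variety whose dimension is quadratic in $n$. The abelian varieties in such a family never degenerate, and the construction in Section \ref{sec:factor} is not available for them.

\section{Preliminaries}\label{sec:prelim}

All fields have characteristic $0$. Unless we say otherwise, curves are smooth, connected, and projective.

\begin{definition}
A principally polarized abelian variety $A$ of dimension $m$ over an algebraically closed field $k$ is \emph{generic} if its moduli point lies over the generic point of $\calA_{m,\Q}$. A tuple $a=(a_1,\ldots,a_s)\in A(k)^s$ is \emph{generic} if it is a generic point of $A^s$ over some field of definition of $A$. For $\nu\in\Z^s$ we write $a(\nu)=\sum\nu_ia_i$.
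\end{definition}

A generic abelian variety is simple, and for a generic tuple the map $\nu\mapsto a(\nu)$ is injective. We will spread out curves in the following two situations.

\begin{lem}\label{lem:spread}
\leavevmode
\begin{enumerate}[(1)]
\item Let $\Phi\subset\Z^s$ be a finite set. Suppose that for one generic $A$ of dimension $m$ and one generic tuple $a$ there is a nonconstant morphism from a curve of genus $g$ to $A$ whose image contains $a(\Phi)$. Then such a morphism exists for every generic $A$ of dimension $m$ and every $a$ in a dense open subset of $A^s$.
\item Let $k_0\subset\C$ be a countable algebraically closed field over which an irreducible subvariety $Z\subseteq S$ and its family of abelian varieties are defined. If $A_z$ is dominated in genus $g$ for one point $z\in Z(\C)$ which is generic over $k_0$, then this holds for every $z$ in a dense open subset of $Z$.
\end{enumerate}
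\end{lem}

\begin{proof}
In (1), choose a level $3$ structure on $A$. The abelian variety, the tuple, the curve, the morphism, and preimages of the points of $a(\Phi)$ are defined over a finitely generated extension of $\Qbar$. They therefore extend to a family over an irreducible $\Qbar$-variety $T$. After shrinking $T$, all the curves are smooth and all the morphisms are nonconstant. The map from $T$ to the $s$-th fiber power of the universal abelian variety is dominant, so its image contains a dense open subset. This subset meets the fiber $A^s$ over every generic $A$.

In (2), we extend the surjection $J(C)\to A_z$ in the same way to a family of surjections over a $k_0$-variety which dominates $Z$.
\end{proof}

Next we recall how a generic abelian variety degenerates.

\begin{prop}[{\cite[\S1]{Mumford}, \cite[Chapters III and IV]{FC}, \cite{BL91}}]\label{prop:raynaud}
Let $m\geq2$. There are a complete algebraically closed non-archimedean field $K$, with value group $\R$ and residue field $k$ of infinite transcendence degree over $\Q$, and a generic abelian variety $A/K$ of dimension $m$, with the following properties.
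\begin{enumerate}[(1)]
\item Over the valuation ring of $K$ there is an extension
\[0\to\Gm\to\mathcal E\to\mathcal B\to0,\]
where $\mathcal B$ is an abelian scheme whose special fiber $A'/k$ is generic of dimension $m-1$. If $E$ is the generic fiber of $\mathcal E$, then $A^\an=E^\an/\Z\pi$ for a point $\pi\in E(K)$.
\item There is a continuous map $\val:E^\an\to\R$ which, in every local trivialization of the torsor $\mathcal E\to\mathcal B$, is the valuation of the $\Gm$-coordinate. It is a homomorphism on $E(K)$, and $\ell:=\val(\pi)>0$.
\item Let $\rho:E(K)\to A'(k)$ be the projection to $\mathcal B$ followed by reduction. Then $e:=\rho(\pi)$ is a generic point of $A'$.
\end{enumerate}
\end{prop}

To obtain these data, one completes the partial compactification of $\calA_m$ (with level structure) at the generic point of a boundary divisor, and then enlarges the field. The boundary divisor parametrizes pairs consisting of a principally polarized abelian variety $A'$ and a point of $A'\cong\operatorname{Pic}^0(A')$, which is the class of the extension by $\Gm$. Parts (1) and (2) describe the Raynaud uniformization. Since the polarization is principal, $\rho(\pi)$ is the extension class up to sign, which gives (3). Note that
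\[(\rho,\val):E(K)\to A'(k)\times\R\]
is surjective and that its fibers are open in the valuation topology.

Finally, let $u:X\to S$ be the uniformization map. An irreducible algebraic subvariety of $X$ is an analytic component of the intersection of $X$ with an algebraic subvariety of its compact dual. We need the following special case of the Ax--Schanuel theorem.

\begin{thm}[Mok, Pila, Tsimerman: {\cite[Theorem 1.1]{MPT}}]\label{thm:as}
Let $Y\subseteq X$ and $Z\subseteq S$ be irreducible algebraic subvarieties, and let $W$ be an irreducible component of $Y\cap u^{-1}(Z)$. If
\[\dim W>\dim Z-\codim Y,\]
then $u(W)$ is contained in a proper weakly special subvariety of $S$.
\end{thm}

\section{Curves through generic points}\label{sec:points}

The main theorem requires a lower bound for the genus of a curve on a generic abelian variety. To prove it by induction on the dimension, we have to allow marked points.

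\begin{definition}
Let $m,g,N$ be positive integers. The pair $(g,N)$ is \emph{$m$-admissible} if there are a generic abelian variety $A$ of dimension $m$, a generic tuple $a\in A^s$ for some $s\geq0$, and a nonconstant morphism $f:C\to A$ from a curve of genus $g$, such that $f(C)$ contains $N$ distinct points of $a(\Z^s)$.
\end{definition}

Since $f$ can be translated, it is enough that the $N$ points lie in one coset of $a(\Z^s)$. In particular, $(g,1)$ is $m$-admissible as soon as a curve of genus $g$ maps nontrivially to $A$.

\begin{prop}\label{prop:step}
Suppose that $m\geq2$ and that $(g,N)$ is $m$-admissible. Then there are an integer $r\geq1$ and $(m-1)$-admissible pairs $(g_1,N_1),\ldots,(g_r,N_r)$ such that
\begin{enumerate}[(1)]
\item $\sum_{i=1}^r(2g_i-2+N_i)\leq2g-2+N$,
\item $\sum_{i=1}^r(N_i+1)\geq2N$,
\item if $r=1$, then $N_1\geq2$.
\end{enumerate}
\end{prop}

We first describe the limit of the curve and then count the special points on it.

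\subsection{The limit curve}

Take $K$, $A$, and the other data from Proposition \ref{prop:raynaud}. By Lemma \ref{lem:spread}(1), there is a set $\Phi\subset\Z^s$ with $N$ elements such that, for every $a$ in a dense open subset $U\subseteq A^s$, some nonconstant morphism from a curve of genus $g$ to $A$ has $a(\Phi)$ in its image.

Choose $b=(b_1,\ldots,b_s)\in A'(k)^s$ such that the tuple $(b_1,\ldots,b_s,e)$ is generic, and put
\[\Lambda=\Z b_1\oplus\cdots\oplus\Z b_s\oplus\Z e\subset A'(k).\]
Choose also real numbers $t_1,\ldots,t_s$ such that $t_1,\ldots,t_s,\ell$ are linearly independent over $\Q$. The tuples $\tilde a\in E(K)^s$ with
\[\rho(\tilde a_i)=b_i,\qquad\val(\tilde a_i)=t_i\qquad(1\leq i\leq s)\]
form a nonempty open set. Its image in $A(K)^s$ is open in the valuation topology, and hence Zariski dense. We can therefore fix such a tuple $\tilde a$ whose image $a$ lies in $U$.

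We obtain a nonconstant morphism $f:C\to A$ from a curve of genus $g$ over $K$, and points $p_\nu\in C(K)$ with $f(p_\nu)=a(\nu)$ for $\nu\in\Phi$. The numbers $t_\nu=\sum\nu_it_i$ are distinct modulo $\ell\Z$, so the points $p_\nu$ are distinct.

Consider the stable model of the pointed curve $(C,(p_\nu))$. Let $\Sigma$ be its dual graph, with one leg for each marked point. For a vertex $v$, let $C_v$ be the normalization of the corresponding component and let $g_v$ be its genus. The \emph{special points} of $C_v$ are the marked points and the branches of nodes. If $n_v$ is their number, then $n_v\geq1$ and
\begin{equation}\label{eq:euler}
\sum_{v}(2g_v-2+n_v)=2g-2+N.
\end{equation}
By stability, every term of this sum is positive.

The map $E^\an\to A^\an$ is a topological covering with group $\Z\pi$. Pulling it back by $f$, we get a covering $\tilde C\to C^\an$ and a morphism $\tilde f:\tilde C\to E^\an$. As $C^\an$ retracts onto $\Sigma$, this covering comes from a covering of graphs $\tilde\Sigma\to\Sigma$, and $\tilde C$ has a semistable formal model with dual graph $\tilde\Sigma$. Let $T$ be the deck transformation given by $\pi$. We use the notation $C_v$ also for vertices of $\tilde\Sigma$, so that $C_{Tv}=C_v$.

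\begin{lem}\label{lem:infinite}
Every connected component of $\tilde\Sigma$ is infinite.
\end{lem}

\begin{proof}
Otherwise the monodromy $\pi_1(\Sigma)\to\Z$ is zero, and $f$ lifts to a morphism $C^\an\to E^\an$. This lift is algebraic by GAGA. After a translation, it factors through a homomorphism $J(C)\to E$. The image $P$ of this homomorphism is an abelian variety, so it meets $\Gm$ in a finite group and $\dim P\leq m-1$. The homomorphism $P^\an\to A^\an$ is again algebraic, and it is zero because $A$ is simple. Hence $f$ is constant, a contradiction.
\end{proof}

Let $t:\tilde\Sigma\to\R$ be the restriction of $\val\circ\tilde f$ to the skeleton. It is continuous and satisfies $t\circ T=t+\ell$.

\begin{lem}\label{lem:reduction}
For the vertices $v$ of $\tilde\Sigma$ there are morphisms $\phi_v:C_v\to A'$ with the following properties.
\begin{enumerate}[(1)]
\item They agree on the two branches of every node. If a point $p\in\tilde C(K)$ reduces to $x\in C_v(k)$, then $\phi_v(x)=\rho(\tilde f(p))$. Moreover, $\phi_{Tv}=\phi_v+e$.
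\item The function $t$ is affine on each edge and constant on each leg.
\item If $\phi_v$ is constant, then the outgoing slopes of $t$ at $v$ have sum $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Compose $\tilde f$ with the projection to the generic fiber of $\mathcal B$. On each quasi-compact open part of the formal model of $\tilde C$, this composition extends to a morphism to the formal completion of $\mathcal B$ after an admissible blow-up \cite{BL93}. We may take the blow-up to be semistable \cite{BL85}. Its exceptional fibers are then connected unions of rational curves, and these map to points of the abelian variety $A'$. So the map on special fibers descends to the original model. This gives the morphisms $\phi_v$ and proves (1).

The formal fiber of a closed point of the model is an open disc or an open annulus. By the above, it maps into a single residue class of $\mathcal B$, over which the torsor $\mathcal E$ is trivial. Hence $\val\circ\tilde f=-\log|w|$ on it, for an invertible analytic function $w$. Such a function has constant absolute value on a disc, and $-\log|w|$ is affine along the skeleton of an annulus \cite[\S2]{BPR}. This proves (2).

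If $\phi_v$ is constant, then a whole neighborhood of $v$, containing all the adjacent discs and annuli, maps into one residue class. We can thus use a single invertible function $w$ on this neighborhood. Scale it so that it has a nonzero reduction $\bar w\in k(C_v)$. The slope of $-\log|w|$ in the direction of $x\in C_v(k)$ is the order of $\bar w$ at $x$ \cite[\S5]{BPR}. It vanishes unless $x$ is a branch of a node. Now (3) holds because the divisor of $\bar w$ has degree $0$.
\end{proof}

\subsection{Counting special points}

We call a vertex $v$ of $\tilde\Sigma$ \emph{essential} if $\phi_v$ is nonconstant. A \emph{cluster} is a connected component of the topological space obtained from $\tilde\Sigma$ by deleting the essential vertices. For instance, a leg attached to an essential vertex is a cluster by itself. An \emph{end} of a cluster $\Omega$ is a pair $(v,x)$, where $v$ is essential and $x$ is a special point of $C_v$ whose edge or leg belongs to $\Omega$.

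By Lemma \ref{lem:reduction}(1), all components, nodes, and marked points that belong to $\Omega$ map to one and the same point $\beta(\Omega)\in A'(k)$. Therefore
\begin{equation}\label{eq:ends}
\phi_v(x)=\beta(\Omega)\quad\text{for every end }(v,x)\text{ of }\Omega.
\end{equation}

\begin{lem}\label{lem:cluster}
Let $\Omega$ be a cluster.
\begin{enumerate}[(1)]
\item The cluster $\Omega$ has finitely many vertices and edges, and it has at least one end.
\item If $t(v)$ has the same value $t_0$ for all ends $(v,x)$ of $\Omega$, then $t=t_0$ on $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\beta(T^j\Omega)=\beta(\Omega)+je$, and $e$ has infinite order. So the clusters $T^j\Omega$ are pairwise distinct, and $\Omega$ maps injectively to the finite graph $\Sigma$. A cluster without ends would be a connected component of $\tilde\Sigma$, contrary to Lemma \ref{lem:infinite}. This proves (1).

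For (2), suppose that the maximum $M$ of $t$ on the closure of $\Omega$ is greater than $t_0$. By Lemma \ref{lem:reduction}(2), it is attained at a vertex $v$, and $v$ is not essential. The outgoing slopes at $v$ are at most $0$ and have sum $0$, so they all vanish. Hence $t=M$ at every neighbor of $v$, and these neighbors are not essential either. Repeating the argument, we find that $\Omega$ has no ends, which contradicts (1). The minimum is treated in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Essential vertices exist by Lemma \ref{lem:cluster}(1). Let $v_1,\ldots,v_r$ represent their orbits under $T$, and put $g_i=g_{v_i}$. Define
\[P_i=\{\phi_{v_i}(x):x\text{ is a special point of }C_{v_i}\}\cap\Lambda,\qquad N_i=\max(\#P_i,1).\]
The pairs $(g_i,N_i)$ are $(m-1)$-admissible. Since $N_i\leq n_{v_i}$, equation \eqref{eq:euler} gives (1).

For $\nu\in\Phi$, let $\tilde p_\nu$ be the lift of $p_\nu$ with $\tilde f(\tilde p_\nu)=\sum\nu_i\tilde a_i$, and let $\Omega_\nu$ be the cluster containing its leg. Then $\beta(\Omega_\nu)=b(\nu)$, and $t=t_\nu$ on this leg. If $\Omega_\nu$ has an end at the vertex $T^jv_i$, then \eqref{eq:ends} shows that
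\[b(\nu)-je\in P_i.\]
Because $b_1,\ldots,b_s,e$ are linearly independent, distinct triples $(\nu,i,j)$ give distinct elements of the disjoint union of the sets $P_i$.

Every $\nu$ occurs in at least one such triple. Suppose that it occurs in only one, say $(\nu,i,j)$. Then all ends of $\Omega_\nu$ lie at the vertex $T^jv_i$, and Lemma \ref{lem:cluster}(2) gives
\[t_\nu=t(v_i)+j\ell.\]
The numbers $t_\nu$ are distinct modulo $\ell\Z$, so for each $i$ this happens for at most one $\nu$. We conclude that $\sum\#P_i\geq2N-r$, which proves (2).

Finally, suppose that $r=1$ and $N_1=1$. By Lemma \ref{lem:infinite}, each connected component of $\tilde\Sigma$ is preserved by a nonzero power of $T$. The component of $v_1$ therefore contains another essential vertex. Following a path between the two, we find a cluster $\Omega$ with ends at vertices $T^jv_1$ and $T^{j'}v_1$, where $j\neq j'$. By \eqref{eq:ends}, the curve $C_{v_1}$ has two special points with images
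\[\beta(\Omega)-je\quad\text{and}\quad\beta(\Omega)-j'e.\]
These are distinct points in one coset of $\Lambda$. Hence $(g_1,2)$ is $(m-1)$-admissible and $n_{v_1}\geq2$. Replacing $N_1$ by $2$ preserves (1) and (2) and gives (3).
\end{proof}

\begin{prop}\label{prop:generic}
Define $h(2)=\sqrt2$ and $h(N)=(N+1)/2$ for $N\neq2$. If $(g,N)$ is $m$-admissible, then
\[2g-2+N\geq2^{(m-1)/2}h(N).\]
In particular, if a curve of genus $g$ has a nonconstant morphism to a generic abelian variety of dimension $m$, then $2g-1\geq2^{(m-1)/2}$.
\end{prop}

\begin{proof}
For $m=1$ the claim follows from $g\geq1$ and $N\geq h(N)$. Let $m\geq2$ and take the pairs $(g_i,N_i)$ from Proposition \ref{prop:step}. By induction and part (1) of that proposition, it suffices to show that
\[\sum_{i=1}^rh(N_i)\geq\sqrt2\,h(N).\]
The function $h$ is increasing, and $h(M)\geq\frac{\sqrt2}{3}(M+1)$ for all $M\geq1$. If $N\geq3$, then part (2) gives
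\[\sum_{i=1}^rh(N_i)\geq\frac{2\sqrt2}{3}N\geq\sqrt2\cdot\frac{N+1}{2}.\]
If $N\leq2$ and $r\geq2$, then the sum is at least $2\geq\sqrt2\,h(N)$. If $N=2$ and $r=1$, then $N_1\geq3$ by part (2), so $h(N_1)\geq2$. If $N=1$ and $r=1$, then $N_1\geq2$ by part (3), so $h(N_1)\geq\sqrt2$.
\end{proof}

\section{Members with a prescribed isogeny factor}\label{sec:factor}

We return to the Shimura variety $S=\Gamma\backslash X$, which we now assume to have positive dimension. We can write $\psi=\Tr_{F/\Q}\Psi$ for a unique form $\Psi$ on $V$, which is alternating if $F$ is totally real and skew-Hermitian if $F$ is imaginary quadratic. Let $G$ be the symplectic group, respectively the special unitary group, of $\Psi$, viewed as an algebraic group over $\Q$. Its adjoint group is $\Q$-simple. The group $G(\R)$ acts transitively on $X$, and $G(\Q)$ is dense in $G(\R)$. Points of $X$ in the same $G(\Q)$-orbit define isogenous abelian varieties.

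We first locate the abelian varieties with a given factor inside $X$.

\begin{lem}\label{lem:subdomain}
Let $B$ be a principally polarized complex abelian variety of dimension $m\geq1$. Suppose that $mn\leq\dim S$, or that $F=\Q$ and $m\leq n$. Then there is a smooth irreducible algebraic subvariety $Y\subseteq X$ with $\codim Y\leq mn$ such that $B$ is an isogeny factor of $A_{u(y)}$ for every $y\in Y$. If $F=\Q$, then $\codim Y=mn-\binom m2$.
\end{lem}

\begin{proof}
Let $\psi_B$ be the Riemann form of $B$. Put $V_B=F\otimes_\Q H_1(B,\Q)$, and equip it with the form
\[(a\otimes x,a'\otimes x')\mapsto\Tr_{F/\Q}(a\overline{a'})\,\psi_B(x,x').\]
This is a hyperbolic space of rank $2m$ over $F$. The complex structure of $B$ induces a polarized $F$-linear complex structure $J_B$ on $V_B\otimes\R$, and the corresponding abelian variety is isogenous to $B^{[F:\Q]}$.

We claim that there is an orthogonal decomposition $V\cong V_B\oplus V'$. Given the claim, we let $Y$ be the set of complex structures $J_B\oplus J'$, where $J'$ runs through the domain attached to $V'$.

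Suppose that $F$ is totally real of degree $d$, and write $n=dn_0$. Then $\dim S=n(n_0+1)/2$, so our assumptions imply that $m\leq n_0$. The claim follows, since $V$ is a symplectic space of rank $2n_0$ over $F$. In this case
\[\codim Y=d\binom{n_0+1}{2}-d\binom{n_0-m+1}{2}=mn-d\binom m2.\]

Suppose that $F$ is imaginary quadratic. After scaling, $\Psi$ is a Hermitian form of some signature $(p,q)$, where $p+q=n$ and $\dim S=pq$. The inequality $mn\leq pq$ implies that $m\leq\min(p,q)-1$. An indefinite Hermitian form of rank at least $3$ is isotropic, by Meyer's theorem applied to the underlying rational quadratic form. We can therefore split off $m$ hyperbolic planes one after another, which proves the claim. In this case
\[\codim Y=pq-(p-m)(q-m)=mn-m^2.\qedhere\]
\end{proof}

The next proposition is a case of the principle that intersections which are expected for dimension reasons do occur \cite{EterovicScanlon,KU}. We include the proof of the form that we need.

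\begin{prop}\label{prop:meet}
Let $Z\subseteq S$ be Hodge generic and let $U\subseteq Z$ be a dense Zariski open subset. Let $Y\subseteq X$ be a smooth irreducible algebraic subvariety with $c:=\codim Y\leq\dim Z$. Then there are $x\in u^{-1}(U)$ and $\gamma\in G(\Q)$ such that $\gamma x\in Y$.
\end{prop}

\begin{proof}
There are only countably many special subvarieties, so we can choose a smooth point $z\in U$ which lies in no proper special subvariety of $S$. A weakly special subvariety is a fiber of a product decomposition of a special subvariety, and this decomposition comes from a splitting of the adjoint group over $\Q$ \cite[Theorem 4.3]{Moonen}. Since the adjoint group of $G$ is $\Q$-simple, the only weakly special subvarieties through $z$ are $\{z\}$ and $S$.

Choose $x_0\in u^{-1}(z)$ and $\gamma_0\in G(\R)$ with $\gamma_0x_0\in Y$. Let $W$ be an irreducible component of $\gamma_0^{-1}Y\cap u^{-1}(Z)$ through $x_0$. If $\dim W>\dim Z-c$, then $\dim W>0$, and Theorem \ref{thm:as} gives a proper weakly special subvariety of positive dimension through $z$. We have just seen that there is none. Hence the intersection has dimension $\dim Z-c$ at $x_0$.

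It follows that there is a small complex ball $\Delta\subset u^{-1}(U)$ of dimension $c$, centered at $x_0$, whose closure meets $\gamma_0^{-1}Y$ only in $x_0$. Near $\gamma_0x_0$, the submanifold $Y$ is the zero set of a holomorphic map $H$ to $\C^c$. After shrinking $\Delta$, the map $H\circ\gamma_0$ is defined on $\overline\Delta$ and has $x_0$ as its only zero. An isolated zero of a holomorphic map between manifolds of the same dimension has positive local degree, so it persists under small perturbations. Thus $H\circ\gamma$ has a zero in $\Delta$ for every $\gamma\in G(\R)$ close enough to $\gamma_0$. We can take such a $\gamma$ in $G(\Q)$.
\end{proof}

\begin{cor}\label{cor:factor}
Let $Z\subseteq S$ be Hodge generic, let $U\subseteq Z$ be a dense Zariski open subset, and let $B$ be a principally polarized complex abelian variety of dimension $m\geq1$. Suppose that $\dim Z\geq mn$, or that $F=\Q$, $m\leq n$, and $\dim Z\geq mn-\binom m2$. Then $B$ is an isogeny factor of $A_z$ for some $z\in U$.
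\end{cor}

\begin{proof}
Apply Proposition \ref{prop:meet} to the subvariety $Y$ from Lemma \ref{lem:subdomain}, and take $z=u(x)$. Then $A_z$ is isogenous to $A_{u(\gamma x)}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:spread}(2), there is a dense open subset $U\subseteq Z$ all of whose members are dominated in genus $g$.

Let $m\geq1$ be an integer which satisfies one of the two assumptions of Corollary \ref{cor:factor}, and let $B/\C$ be a generic abelian variety of dimension $m$. For some $z\in U$ we get surjective homomorphisms
\[J(C)\to A_z\to B,\]
where $C$ has genus $g$. So $C$ has a nonconstant morphism to $B$, and Proposition \ref{prop:generic} gives
\begin{equation}\label{eq:final}
2g-1\geq2^{(m-1)/2}.
\end{equation}
This proves the second assertion of the theorem.

The first assertion is clear if $\dim Z<n$. Otherwise, we use \eqref{eq:final} with $m=\lfloor\dim Z/n\rfloor$ and obtain
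\[\dim Z<(m+1)n\leq\bigl(2\log_2(2g-1)+2\bigr)n<2n\log_2(4g).\qedhere\]
\end{proof}

A Hodge generic subvariety of $\calA_n$ lifts to a Hodge generic subvariety of the same dimension in the moduli space with level $3$ structure. Hence Theorem \ref{thm:main} applies to it.

\begin{proof}[Proof of Corollary \ref{cor:single}]
Let $Z$ be the smallest subvariety of $\calA_n$ which is defined over $\Qbar$ and contains the moduli point of $A$. It is Hodge generic of dimension $D$. Since $A$ is simple, a curve of geometric genus $g$ on $A$ shows that $A$ is dominated in genus $g$. Lemma \ref{lem:spread}(2) with $k_0=\Qbar$ and Theorem \ref{thm:main} now give $D<2n\log_2(4g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prym}]
The very general member $A$ of $Z$ is simple. The given cycle has degree $cn$ with respect to $\theta$, and $3\theta$ is very ample. So an irreducible component of the cycle is a projective curve of degree at most $3cn$, and its geometric genus $g$ is at most $(3cn)^2/2$. By Lemma \ref{lem:spread}(2) and Theorem \ref{thm:main},
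\[\dim Z<2n\log_2(18c^2n^2)<4n\log_2(5cn).\qedhere\]
\end{proof}

\end{document}
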